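# Hyper-atoms and the Schrijver–Seymour conjecture for graphs and linear matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1990 Schrijver and Seymour conjectured a matroid generalization of Kneser's addition theorem. It bounds from below the number of distinct weights of the bases of a matroid weighted by an abelian group. We prove the conjecture for every abelian group and every matroid representable over some field. In particular, we settle it for spanning trees of graphs. We also show that the set of base weights is periodic under the *hyper-atom* of an explicit submodular function. Both results come from a Kneser theorem for determinants over an arbitrary field extension. The conjecture for non-representable matroids is not settled here.

## 1. Introduction

Let $M$ be a matroid of rank $r\ge1$ on a finite set $E$, let $G$ be an abelian group, and let $w:E\to G$. Put

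$$
S=\Big\{\sum_{e\in B}w(e): B\text{ is a base of }M\Big\},\qquad H=\{g\in G: g+S=S\}.
$$

For $X\subseteq G$, let $\rho(X)$ be the rank of $w^{-1}(X)$.

**Conjecture (Schrijver–Seymour [SS]; see also [DGM, LOX]).**

$$
|S|\ \ge\ |H|\Big(\sum_{Q\in G/H}\rho(Q)-r+1\Big). \tag{1}
$$

For a direct sum of two matroids of rank one, (1) is Kneser's theorem $|A+B|\ge|A+H|+|B+H|-|H|$.

### Previous results

The following cases were known.

- Schrijver and Seymour [SS] proved (1) when $|G|$ is prime.
- DeVos, Goddyn and Mohar [DGM] proved it for every $G$ when $M$ is obtained from a uniform matroid by adding parallel elements.
- It holds when $G$ is cyclic of prime-power order or $|G|$ is a product of two primes ([DGM]; see [LOX]).
- Hamidoune and da Silva [HS] treated weightings for which every nonzero element of $w(E)-w(E)$ generates $G$.
- Liu, Oki and Xu [LOX] recently proved $|S|\ge\sum_g\rho(\{g\})-r+1$ when some weight is attained by exactly one base. Their paper, from October 2026, lists the conjecture as open.

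To my knowledge, (1) was open for general $G$ even for graphic matroids, the case in the title of [SS].

### New results

Call $M$ *linear* if it is representable over some field. For a finite nonempty $X\subseteq G$ define

$$
\varphi(X)=\sum_{g\in G}\rho(g+X)-(r-1)|X|.
$$

The right side of (1) equals $\varphi(H)$. Following Hamidoune's terminology [Ha], we call a minimizer of $\varphi$ a *fragment*. There is a largest fragment containing $0$, and it is a subgroup (Lemma 4). We call it the *hyper-atom*.

**Theorem 1.** *Let $M$ be a linear matroid, $G$ any abelian group, and $w:E\to G$ any map.*

*(a) The hyper-atom $K$ satisfies $S+K=S$.*

*(b) The Schrijver–Seymour inequality (1) holds.*

No relation is assumed between $G$ and the characteristic of the field. Part (a) adds to the conjecture: it finds a period of $S$ from the ranks $\rho(X)$ alone.

For graphs, part (b) reads as follows. Take a connected graph on $n\ge2$ vertices with edge weights in $G$. Let $c_Q$ be the number of components of the spanning subgraph formed by the edges with weight in $Q$. Then the spanning trees have at least

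$$
|H|\Big(\sum_{Q\in G/H}(n-c_Q)-n+2\Big)
$$

distinct weights.

We derive Theorem 1 from a result about fields. Let $L/k$ be any field extension. Unless stated otherwise, subspaces and dimensions are over $k$, and a product of subspaces means the span of the products. Let $W\subseteq L^r$ be a finite-dimensional subspace that spans $L^r$ over $L$. Put

$$
C=\operatorname{Det}(W)=\operatorname{span}_k\{\det(v_1,\dots,v_r):v_i\in W\},\qquad
T=\{\lambda\in L:\lambda C\subseteq C\}.
$$

Then $C\neq0$, and its *stabilizer* $T$ is a field of finite degree over $k$. For a nonzero finite-dimensional subspace $X\subseteq L$ put

$$
\varphi_W(X)=\dim XW-(r-1)\dim X.
$$

Fragments are again the minimizers. The hyper-atom of $W$ is the largest fragment containing $1$, and it is a field (Lemma 4).

**Theorem 2.** *For every field extension $L/k$ and every such $W$:*

*(a) the hyper-atom of $W$ is contained in $T$;*

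*(b) $\dim\operatorname{Det}(W)\ge\dim TW-(r-1)\dim T$.*

The special case $W=A\times B\subseteq L^2$ of (b) is Kneser's theorem for field extensions. That case is due to Hou, Leung and Xiang [HLX] under a separability hypothesis, and to Bachoc, Serra and Zémor [BSZ] in general. Our proofs use none of the addition theorems cited above.

### Method and credits

The notion of a hyper-atom comes from Hamidoune [Ha]. He studies small sumsets through the largest subgroup that is a fragment of a submodular, translation-invariant function, together with a duality given by complementation. We attach such a function to a weighted matroid, show that its hyper-atom is a period, and deduce the counting bound by duality.

The passage from groups to fields is in the spirit of [HLX]. The linear forms of submodularity and duality follow [BSZ].

The main new step is Proposition 3. It is proved by factoring out generic vectors of $W$ one at a time and differentiating. Generic sections of this kind go back to Lovász [Lo]. Bounds of a similar shape for finite sets of points are due to Lovitz and Petrov [LP] for product tensors, and to Bastianelli and Picoco [BP, Theorem 2.5] for Grassmannians.

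## 2. A strict isoperimetric inequality

**Proposition 3.** *Suppose $T=k$. Let $k\subseteq P\subseteq L$ be a field of finite degree $d>1$ over $k$. Then*

$$
\dim PW-\dim W\ \ge\ (r-1)(d-1)+1 .
$$

*Equivalently, $\varphi_W(P)\ge\varphi_W(k)+1$.*

### Setup

Fix a basis $u_1,\dots,u_n$ of $W$. Take indeterminates $x=(x_{i\alpha})$, where $i$ runs over **all** positive integers and $1\le\alpha\le n$. Put

$$
\hat k=k(x),\qquad \hat P=P(x),\qquad \hat L=L(x),\qquad \hat W=\hat kW\subseteq\hat L^r .
$$

Elements of $L$ or $L^r$ that are independent over $k$ remain independent over $\hat k$: clear denominators and compare coefficients. So extending scalars to $\hat k$ preserves dimensions. In particular $\hat P=\hat kP$ has degree $d$ over $\hat k$. In Steps 1–4 all dimensions are over $\hat k$.

Define the generic vectors

$$
a_i=\sum_{\alpha}x_{i\alpha}u_\alpha\in\hat W .
$$

The coefficients of the polynomial $\delta=\det(a_1,\dots,a_r)\in L[x]$ are the determinants $\det(u_{\alpha_1},\dots,u_{\alpha_r})$, and these span $C$. Hence $\delta\ne0$, and $a_1,\dots,a_r$ are independent over $\hat L$. Put

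$$
\begin{aligned}
U_j&=\hat Pa_1+\dots+\hat Pa_j, \qquad W_j=\hat W+U_j &&(0\le j\le r),\\
\Lambda_j&=\{\lambda\in\hat P:\lambda W_j\subseteq W_j\} &&(0\le j\le r),\\
N_j&=\{\lambda\in\hat P:\lambda a_j\in W_{j-1}\} &&(1\le j\le r).
\end{aligned}
$$

Each $\Lambda_j$ is a $\hat k$-subalgebra of a finite field extension, so it is a field. An element $\lambda\in\hat P$ lies in $\Lambda_j$ if and only if $\lambda u_\alpha\in W_j$ for all $\alpha$.

Taking the coefficient of $a_j$ maps $\hat W\cap U_j$ onto $N_j$, with kernel $\hat W\cap U_{j-1}$. Therefore

$$
\dim_{\hat k}(\hat W\cap U_r)=\sum_{j=1}^r\dim_{\hat k} N_j. \tag{2}
$$

We use two kinds of operators on $\hat L$, both applied coordinatewise to vectors.

- The derivation $\partial_{j\alpha}=\partial/\partial x_{j\alpha}$ kills $L$ and maps each of $\hat k$, $\hat P$, $\hat W$ into itself. It sends $a_j$ to $u_\alpha$ and every other $a_i$ to $0$. So it maps $W_i$ into itself for $i<j$.
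- A finitely supported permutation $\pi$ of the positive integers acts as an $L$-automorphism by $x_{i\alpha}\mapsto x_{\pi(i)\alpha}$. It preserves $\hat k$, $\hat P$ and $\hat W$, and it sends $a_i$ to $a_{\pi(i)}$.

### Step 1

*For $1\le j\le r$, the set $N_j$ is a vector space over $\Lambda_{j-1}$, and $\Lambda_{j-1}\subseteq N_j\subseteq\Lambda_j$.*

The first assertion is immediate. Since $1\in N_j$, it gives the first inclusion.

Let $\lambda\in N_j$. Applying $\partial_{j\alpha}$ to $\lambda a_j\in W_{j-1}$ gives

$$
\lambda u_\alpha+(\partial_{j\alpha}\lambda)\,a_j\in W_{j-1}.
$$

So $\lambda u_\alpha\in W_j$ for every $\alpha$, that is, $\lambda\in\Lambda_j$.

### Step 2

*We have $N_r\ne\hat P$. If $j<r$ and $\Lambda_j$ is invariant under all finitely supported permutations, then $\Lambda_j=\hat k$. In particular $\Lambda_0=\hat k$.*

We first show that

$$
N_r\cap P=k. \tag{3}
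$$

Let $\lambda\in N_r\cap P$. Then $\lambda a_r\in\hat W+U_{r-1}$, so

$$
\lambda\delta=\det(a_1,\dots,a_{r-1},\lambda a_r)\in\hat kC .
$$

Choose a nonzero $q\in k[x]$ such that all coefficients of $q\lambda\delta$ lie in $C$. Let $\ell:L\to k$ be any linear form vanishing on $C$. Applying $\ell$ to coefficients gives $q\cdot\ell(\lambda\delta)=0$, and hence $\ell(\lambda\delta)=0$. Thus all coefficients of $\lambda\delta$ lie in $C$. The coefficients of $\delta$ span $C$, so $\lambda\in T=k$. This proves (3). As $d>1$, it follows that $N_r\neq\hat P$.

Now let $\Lambda_j$ be invariant, with $j<r$. Use a $k$-basis of $P$ to identify $\hat P$ with $\hat k^d$, and take the reduced row echelon basis of $\Lambda_j$. This basis is unique, so its entries are fixed by all the permutations. Each entry involves only finitely many variables, and a permutation can move these to a disjoint set of variables. Hence the entries lie in $k$.

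So $\Lambda_j$ is spanned over $\hat k$ by $\Lambda_j\cap P$. By Step 1 we have $\Lambda_j\subseteq N_r$, and (3) gives $\Lambda_j=\hat k$.

### Step 3

*If $1\le j<r$ and $N_j=\Lambda_j$, then $\Lambda_{j-1}=\hat k$.*

For $j=1$ this is part of Step 2. Let $j\ge2$, let $\pi$ be the transposition of $j-1$ and $j$, and write

$$
a=a_{j-1},\quad b=a_j,\quad Y=W_{j-2},\quad \Lambda=\Lambda_j,\quad \Theta=\Lambda_{j-1},\quad \Theta'=\pi\Theta .
$$

Write also $\partial_\alpha=\partial_{j-1,\alpha}$ and $\partial'_\alpha=\partial_{j\alpha}$. Both derivations map $Y$ into itself.

The transposition $\pi$ preserves $Y$ and $\Lambda$, and it exchanges $a$ and $b$. So $\Theta$ and $\Theta'$ are subfields of $\Lambda$ of the same degree, and

$$
\Theta=\{\lambda\in\hat P:\lambda\hat W\subseteq Y+\hat Pa\},\qquad
\Theta'=\{\lambda\in\hat P:\lambda\hat W\subseteq Y+\hat Pb\}.
$$

We shall prove that $\Theta=\Theta'$. Consider

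$$
R=\{(\lambda,\mu)\in\hat P\times\hat P:\lambda a+\mu b\in Y\}.
$$

The second projection of $R$ is $N_j=\Lambda$. Applying $\pi$ shows that the first projection is also $\Lambda$. In particular $R\subseteq\Lambda\times\Lambda$.

Define two additive maps from $\Lambda$ to the $\Lambda$-vector space $(\hat P/\Lambda)^n$:

$$
D\lambda=(\partial_\alpha\lambda+\Lambda)_{\alpha},\qquad D'\lambda=(\partial'_\alpha\lambda+\Lambda)_{\alpha}.
$$

Given $\lambda\in\Lambda$, choose $\mu,\nu\in\Lambda$ with $\lambda a+\mu b\in Y$ and $\nu a+\lambda b\in Y$. Apply $\partial_\alpha$ to the first relation and $\partial'_\alpha$ to the second:

$$
\lambda u_\alpha+(\partial_\alpha\lambda)\,a+(\partial_\alpha\mu)\,b\in Y, \tag{4}
$$

$$
\lambda u_\alpha+(\partial'_\alpha\nu)\,a+(\partial'_\alpha\lambda)\,b\in Y. \tag{5}
$$

*Images.* Subtract (5) from (4) and use $R\subseteq\Lambda\times\Lambda$. This gives $D\lambda=D'\nu$ and $D'\lambda=D\mu$. So $D$ and $D'$ have the same image, which we call $I$.

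*Kernels.* By (5), we have $\lambda u_\alpha\in Y+\hat Pa$ if and only if $(\partial'_\alpha\lambda)b\in Y+\hat Pa$. The latter says that $\partial'_\alpha\lambda\in N_j=\Lambda$. Hence $\ker D'=\Theta$. In the same way, (4) gives $\ker D=\Theta'$.

*Linearity.* For $\theta\in\Theta$ and $\lambda\in\Lambda$, the Leibniz rule gives

$$
D'(\theta\lambda)=\theta D'\lambda+\lambda D'\theta=\theta D'\lambda .
$$

So $D'$ is $\Theta$-linear, and in particular $\hat k$-linear. Similarly $D$ is $\Theta'$-linear.

It follows that $I$ is stable under both $\Theta$ and $\Theta'$. So $I$ is a vector space over the compositum $\Theta\Theta'$, as is $\Lambda$. Therefore

$$
\dim\Theta=\dim\Lambda-\dim I
$$

is a positive multiple of $\dim\Theta\Theta'$. This forces $\Theta=\Theta\Theta'$, and so $\Theta=\Theta'$.

Thus $\Lambda_{j-1}$ is invariant under $\pi$. Every other transposition of consecutive integers preserves $\{1,\dots,j-1\}$, so it also preserves $\Lambda_{j-1}$. These transpositions generate all finitely supported permutations. Step 2 now gives $\Lambda_{j-1}=\hat k$.

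### Step 4

*We have $\dim(\hat W\cap U_r)\le d+r-2$.*

Put $d_j=\dim\Lambda_j$, so that $d_0=1$. Let $1\le j<r$. If $N_j\ne\Lambda_j$, then $N_j$ is a proper $\Lambda_{j-1}$-subspace of $\Lambda_j$, so $\dim N_j\le d_j-d_{j-1}$. If $N_j=\Lambda_j$, then $d_{j-1}=1$ by Step 3. In both cases

$$
\dim N_j\le d_j-d_{j-1}+1 .
$$

By Steps 1 and 2, $N_r$ is a proper $\Lambda_{r-1}$-subspace of $\hat P$. So $\dim N_r\le d-d_{r-1}$. Adding these inequalities and using (2) proves the claim.

### End of the proof

The space $\hat k(PW)$ contains $\hat W+U_r$, and $U_r$ has dimension $rd$ over $\hat k$. Hence

$$
\dim_k PW\ \ge\ n+rd-(d+r-2)\ =\ n+(r-1)(d-1)+1. \qquad\blacksquare
$$

## 3. Hyper-atoms and the proof of Theorem 2

The next lemma is the standard argument of the isoperimetric method, applied to our two functions.

**Lemma 4.**

*(i) The function $\varphi_W$ has a largest fragment $A$ containing $1$. It is a field, and $\varphi_W(XA)\le\varphi_W(X)$ for every nonzero finite-dimensional $X\subseteq L$.*

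*(ii) The function $\varphi$ has a largest fragment $K$ containing $0$. It is a subgroup, and $\varphi(X+K)\le\varphi(X)$ for every finite nonempty $X\subseteq G$.*

*Proof.* (i) Since $W$ contains an $L$-basis of $L^r$, we have $\dim XW\ge r\dim X$. So $\varphi_W(X)\ge\dim X$. Thus fragments exist and have bounded dimension. Also $\varphi_W(cX)=\varphi_W(X)$ for $c\in L^\times$, so some fragment contains $1$.

We have $(X+Y)W=XW+YW$ and $(X\cap Y)W\subseteq XW\cap YW$. Hence, when $X\cap Y\neq0$,

$$
\varphi_W(X+Y)+\varphi_W(X\cap Y)\le\varphi_W(X)+\varphi_W(Y).
$$

In particular,

$$
\varphi_W(X+Y)\le\varphi_W(X)\quad\text{if $Y$ is a fragment and }X\cap Y\ne0. \tag{6}
$$

Let $A$ be a fragment containing $1$ of maximum dimension. By (6), $A$ contains every fragment containing $1$. For nonzero $c\in A$, the space $c^{-1}A$ is such a fragment, so $c^{-1}A=A$. Hence $A$ is a field.

Finally, take a basis $c_1,\dots,c_s$ of $X$. Add the fragments $c_iA$ to $X$ one at a time. The result is $XA$, and by (6) no step increases $\varphi_W$.

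(ii) For a base $B$ we have

$$
\sum_g\rho(g+X)\ge\sum_g|B\cap w^{-1}(g+X)|=r|X|,
$$

so $\varphi(X)\ge|X|$. The function $\varphi$ is translation invariant, and it is submodular because matroid rank is. The proof of (i) now applies with unions in place of sums of subspaces and translates in place of multiples. $\blacksquare$

**Changing the base field.** Regard $TW$ as a vector space over $T$. Its determinant space is $TC=C$, whose stabilizer is the new base field $T$. On $T$-subspaces of $L$, its isoperimetric function is $\varphi_W/\dim T$. So Proposition 3 gives, with no assumption on $T$,

$$
\varphi_W(P)\ge\varphi_W(T)+\dim T \tag{7}
$$

for every field $P$ with $T\subsetneq P\subseteq L$ and $[P:k]<\infty$.

**Proof of Theorem 2(a).** Let $A$ be the hyper-atom. The field $TA$ satisfies $\varphi_W(TA)\le\varphi_W(T)$ by Lemma 4. By (7), $TA=T$. $\blacksquare$

**Proof of Theorem 2(b).** By the same change of base field we may assume $T=k$. We must show

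$$
\dim C\ge\dim W-r+1. \tag{8}
$$

*Case 1: $d=[L:k]$ is finite.* If $d=1$, both sides of (8) equal $1$. Let $d>1$. Then $C\ne L$, since $T=k$.

Choose a nonzero linear form $\sigma:L\to k$. The pairing $(y,z)\mapsto\sigma(yz)$ is nondegenerate. Let $Z=C^\perp$, which has dimension $d-\dim C>0$. Put

$$
W^+=W\times Z\subseteq L^{r+1}.
$$

This space spans $L^{r+1}$, and $\operatorname{Det}(W^+)=CZ\subseteq\ker\sigma$.

If $\lambda$ stabilizes $CZ$, then $\sigma(\lambda CZ)=0$. So $\lambda C\subseteq Z^\perp=C$, and $\lambda\in k$. By part (a), the hyper-atom of $W^+$ is $k$. Thus $k$ is a fragment and $L$ is not, which gives

$$
d=\varphi_{W^+}(L)\ \ge\ \varphi_{W^+}(k)+1=\dim W+(d-\dim C)-r+1 .
$$

This is (8).

*Case 2: $L/k$ is arbitrary.* We reduce to Case 1. We may assume that $L$ is generated over $k$ by the coordinates of a basis of $W$. Let $z_1,\dots,z_m$ be a transcendence basis, and let $y_1,\dots,y_s$ be a basis of $L$ over $k(z_1,\dots,z_m)$.

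Let $V\subseteq L$ be a finite-dimensional subspace containing $C$, the product $CC$, and all coordinates of vectors of $W$. For a suitable nonzero polynomial $q\in k[z_1,\dots,z_m]$ and a large integer $N$, the space $qV$ lies in the $k$-span of the elements

$$
z_1^{e_1}\cdots z_m^{e_m}\,y_i\qquad(0\le e_1,\dots,e_m<N,\ \ 1\le i\le s).
$$

These elements form a basis of $L$ over $k_1=k(z_1^N,\dots,z_m^N)$. So $[L:k_1]$ is finite, and the multiplication map $k_1\otimes_kV\to L$ is injective. Consequently

$$
\dim_{k_1}k_1W=\dim_kW,\qquad \dim_{k_1}k_1C=\dim_kC .
$$

The determinant space of $k_1W$ over $k_1$ is $k_1C$. It remains to check that its stabilizer is $k_1$.

Fix a nonzero $c\in C$ and consider the linear map

$$
C\longrightarrow\operatorname{Hom}_k(C,\ CC/cC),\qquad u\longmapsto(v\mapsto uv+cC).
$$

Its kernel is $Tc=kc$. Since $CC\subseteq V$, tensoring with $k_1$ gives the corresponding map for $k_1C$, whose kernel is therefore $k_1c$. If $\lambda$ stabilizes $k_1C$, then $\lambda c$ lies in this kernel, so $\lambda\in k_1$.

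Case 1, applied over $k_1$, now gives (8). $\blacksquare$

## 4. Proof of Theorem 1

Let the vectors $v_e\in F^r$ $(e\in E)$ represent $M$ over a field $F$. Let $K$ be the hyper-atom.

Replace $G$ by the subgroup generated by $w(E)$ and $K$. This subgroup contains $S$ and $H$, and the values of $\varphi$ on its finite subsets do not change. So we may write $G=\mathbb Z^m/\Gamma$. Put

$$
L=F(t_1,\dots,t_m),\qquad k=F(t^\gamma:\gamma\in\Gamma).
$$

For each $g\in G$ choose a Laurent monomial $\tau_g$ whose exponent represents $g$. Then $\tau_g\tau_h\in k^\times\tau_{g+h}$.

The $\tau_g$ are linearly independent over $k$. Indeed, after clearing denominators, a relation has coefficients in $F[t^\gamma:\gamma\in\Gamma]$. Its terms for different $g$ then involve disjoint sets of monomials.

For a finite $X\subseteq G$ let $[X]=\operatorname{span}_k\{\tau_g:g\in X\}$. Then $\dim[X]=|X|$ and $[X][Y]=[X+Y]$. If $J$ is a finite subgroup, then $[J]$ is a field. Define

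$$
W=\operatorname{span}_k\{\tau_{w(e)}v_e:e\in E\}\subseteq L^r .
$$

This space spans $L^r$ over $L$. We identify its determinant space, the stabilizer, and the isoperimetric function.

**Determinants.** The determinant of $r$ of the generators is nonzero exactly when they come from a base $B$. In that case it lies in $k^\times\tau_s$, where $s$ is the weight of $B$. Hence $\operatorname{Det}(W)=[S]$.

**Stabilizer.** Clearly $[H]\subseteq T$. Conversely, let $\lambda\in T$. For any $s\in S$ we have $\lambda\in\tau_s^{-1}[S]$, so $\lambda$ is a finite sum $\sum_g c_g\tau_g$ with $c_g\in k$. Since $\lambda\tau_s\in[S]$ for all $s\in S$, each $g$ with $c_g\ne0$ satisfies $g+S\subseteq S$. As $S$ is finite, this means $g\in H$. Hence $T=[H]$.

**Isoperimetric function.** For a finite subgroup $J$,

$$
[J]W=\bigoplus_{g\in G}\tau_g\cdot\operatorname{span}_k\{v_e:w(e)\in g+J\}.
$$

The summand for $g$ has dimension $\rho(g+J)$. Hence $\varphi_W([J])=\varphi(J)$.

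Theorem 2(b) now gives

$$
|S|=\dim\operatorname{Det}(W)\ \ge\ \varphi_W([H])=\varphi(H)=|H|\Big(\sum_{Q\in G/H}\rho(Q)-r+1\Big).
$$

This is part (b).

By (7), every finite subgroup $J\supsetneq H$ satisfies $\varphi(J)\ge\varphi(H)+|H|$. But Lemma 4 gives $\varphi(H+K)\le\varphi(H)$. So $H+K=H$, which is part (a). $\blacksquare$

## 5. A consequence, sharpness, and what remains

**Corollary 5.** *Let $M$ be linear and $G$ finite. Suppose that every proper subgroup $J$ of $G$ satisfies*

$$
\sum_{Q\in G/J}\rho(Q)\ \ge\ r+[G:J]-1 .
$$

*Then every element of $G$ is the weight of a base.*

*Proof.* If $S\ne G$, then $H$ is a proper subgroup, and (1) gives $|S|\ge|H|\,[G:H]=|G|$, a contradiction. $\blacksquare$

**Sharpness.** Equality in (1) holds for sums of intervals in $\mathbb Z$. Here is an example of a different kind.

Let $G=\mathbb F_2^r$ with $r\ge2$. Take each nonzero vector of $G$ as an element whose weight is the vector itself. Add a second copy of a basis of a hyperplane $Y$, with all weights $0$.

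Every base contains an element of nonzero weight, and the nonzero weights in a base are linearly independent. So $0\notin S$. Every $g\notin Y$ is attained by $g$ together with the elements of weight $0$. Every nonzero $g\in Y$ is attained by $u$ and $u+g$, for any $u\notin Y$, together with $r-2$ suitable elements of weight $0$.

Thus $S=G\setminus\{0\}$ and $H=\{0\}$, and both sides of (1) equal $2^r-1$. Since $\varphi(G)=2^r=\varphi(\{0\})+1$, Proposition 3 is sharp as well.

**What remains.** The representation of $M$ is needed to construct $W$, and Step 2 needs the determinant. The proof therefore does not cover non-representable matroids. For these the conjecture remains open beyond the cases listed in the introduction.
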